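\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem*{rquestions}{Research questions}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}:\ }

\begin{document}
\title{Random Lipschitz Selections and Optimal $L_1$-Embeddings of Finite Multiset Spaces}
\author{Claude}
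\date{Autonomous unpublished manuscript}

\begin{abstract}
The $n$th multiset space $X[n]$ of a metric space $(X,d)$ is the set of unordered $n$-tuples in $X$, with the earth mover's distance $W$. A basic question about this space is how well it embeds into $L_1$ when $X$ does. For the Hamming cube of dimension $p$, the known bounds on the distortion are of order $\min\{p,\log n\}$ from below (Khot and Naor) and $\log n\log p$ from above (Andoni, Indyk and Krauthgamer).

We close this gap. If $X\subset L_1$, then a uniformly distributed point $\sigma(\mu)$ can be drawn from every $\mu\in X[n]$ simultaneously, in such a way that $\E\,d(\sigma(\mu),\sigma(\nu))\le 8\ln(n+1)\,W(\mu,\nu)$. Consequently, for every metric space $X$, the $L_1$-distortion of $X[n]$ is at most $8\ln(n+1)$ times that of $X$, with no dependence on dimension or aspect ratio. For the cube, the optimal distortion has order $\min\{p,\log n\}$. We also show that such selections need a constant of order $\log n$ already in the plane, and that for measures with $s$ atoms of arbitrary weights their optimal constant has order $s$.
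\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Basic setup}
Let $(X,d)$ be a metric space and $\cP(X)$ the set of finitely supported probability measures on $X$. The \emph{transportation distance} on $\cP(X)$ is
\[
W(\mu,\nu):=\min_\pi\sum_{x,y}\pi(x,y)\,d(x,y),
\]
where $\pi$ runs over the couplings of $\mu$ and $\nu$. The $n$th \emph{multiset space} of $X$ is
\[
X[n]:=\Big\{\tfrac1n\textstyle\sum_{i=1}^n\delta_{x_i}:x_1,\dots,x_n\in X\Big\}\subset\cP(X).
\]
By Birkhoff's theorem, $nW$ restricted to $X[n]$ is the least cost of a perfect matching, known as the \emph{earth mover's distance}. Thus $X[n]$ is the analog, with multiplicities, of the space $X(n)$ of subsets with at most $n$ points.

The \emph{$L_1$-distortion} $c_1(M)$ of a metric space $M$ is the infimum of all $D$ for which some map $\Phi$ from $M$ to an $L_1$-space satisfies $d(a,b)\le\|\Phi(a)-\Phi(b)\|_1\le D\,d(a,b)$ for all $a,b\in M$.

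A \emph{random selection} on a set $\mathcal M\subset\cP(X)$ is a family of random points $\sigma(\mu)$, $\mu\in\mathcal M$, on one probability space, such that $\sigma(\mu)$ has law $\mu$. Since $(\sigma(\mu),\sigma(\nu))$ couples $\mu$ with $\nu$, we always have
\begin{equation}\label{coupling}
W(\mu,\nu)\le\E\,d(\sigma(\mu),\sigma(\nu)).
\end{equation}
We write $\Lip(\sigma)$ for the least $L$ such that $\E\,d(\sigma(\mu),\sigma(\nu))\le L\,W(\mu,\nu)$ on $\mathcal M$.

\subsection{Motivation and related work}
Images and documents are often recorded as clouds of $n$ feature vectors and compared by the earth mover's distance. An embedding of $X[n]$ into $L_1$ makes the hashing and nearest neighbor methods of $L_1$ \cite{IM} available for such data, at the price of the distortion.

The first embeddings depend on the size of $X$. Charikar \cite{Ch}, using the rounding scheme of Kleinberg and Tardos \cite{KT} and random trees, obtained a bound that becomes $O(\log|X|)$ with the trees of \cite{FRT}. Indyk and Thaper \cite{IT} obtained $O(p\log\Delta)$ for the grid $\{1,\dots,\Delta\}^p$. Random selections were studied systematically by Li and Anantharam \cite{LA}, under the name of pairwise multi-marginal optimal transport. Lower bounds for the space of all measures on a grid are given in \cite{NS,GORY}.

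In high dimension the relevant parameter is $n$. Andoni, Indyk and Krauthgamer \cite{AIK} proved the upper bounds $O(\log n\log p)$ for $X=\{0,1\}^p$ and $O(\log n\log(p\Delta))$ for grids in $\ell_1^p$. When $p$ is a power of $n$, this is $O(\log^2n)$, whereas the lower bound of Khot and Naor \cite{KN} has order $\log n$. The following questions remained.

\begin{rquestions}
(i) If $X\subset L_1$, is $c_1(X[n])=O(\log n)$, regardless of the dimension and aspect ratio of $X$? (ii) Can such a bound be achieved by a random selection?
\end{rquestions}

Later work came close to the order $\log n$ by relaxing the requirement of an embedding into $L_1$. For the plane, Backurs and Indyk \cite{BI} reached $O(\log n)$ with the target $\ell_{1-\varepsilon}$. Following the analysis of tree matchings in \cite{BDIRW}, Chen, Jayaram, Levi and Waingarten \cite{CJLW} estimated the distance between two given multisets within a factor $\log n\,(\log\log n)^{O(1)}$, using a tree whose edge weights depend on both multisets. Jayaram, Waingarten and Zhang \cite{JWZ} obtained the same factor for hash functions that depend on the data set. To our knowledge, the bounds of \cite{AIK} have remained the best for embeddings. Related questions, on Hilbert space embeddings and on Lipschitz retractions of symmetric products, are treated in \cite{BDMQV,Ko}.

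\subsection{Objectives and contributions}
We answer both questions positively. For $X\subset L_1$, Theorem \ref{SelThm} gives a random selection on $X[n]$ with $\Lip(\sigma)\le8\ln(n+1)$. Theorem \ref{EmbThm} deduces that
\[
c_1(X[n])\le8\ln(n+1)\,c_1(X)\qquad\text{for every metric space }X.
\]
With the lower bound of \cite{KN}, this determines the order of the distortion for every Hamming cube (Corollary \ref{CubeCrl}). It also gives hash functions with approximation factor $O(\log n)$ that do not depend on the data set (Corollary \ref{HashCrl}). In Theorem \ref{LowThm} we prove that $\Lip(\sigma)$ must grow like $\log n$ in every normed space of dimension at least $2$, and like $s$ for measures with $s$ atoms of arbitrary weights.

Our construction resembles the method of Akofor's thesis \cite[Sections 3.4, 4.1, 4.2]{Ak}, which has antecedents in the theory of multiple-valued functions \cite{DS}. There a finite set is split into clusters, and each cluster is handled separately, at its own size. Competing splittings are blended with a Lipschitz partition of unity. We split at all scales, and we let random cuts do the blending. A change in the clustering then costs only the radius of the cluster that the multiset actually has at that place, rather than the ambient scale. These radii add up to $\log n$. Our lower bound for selections combines nested clusters with a fact that also underlies the obstruction to a retraction $S^1(2)\to S^1$ used in \cite[Section 5.3]{Ak}: a half-turn exchanges two points.

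Two of our ingredients are known. Sampling down a hierarchy with shared randomness goes back to \cite{KT,Ch}, and the form with exponential variables is used in \cite{LA}. Charging average distances inside a random cell to the decrease of the logarithm of its mass is an idea of \cite{CJLW}, in the spirit of \cite{FRT}. What is new is that the sampler pays exactly these average distances without having to know the second multiset (Lemma \ref{InsLmm}), and that they can be summed with no loss (Lemma \ref{SepLmm}).

\subsection{Descriptive summary}
Section \ref{Clus} introduces random clusters and estimates their radii. Section \ref{SelI} constructs the selection. Section \ref{Emb} contains the consequences for embeddings and hashing. Section \ref{SelII}, which is independent of the construction, proves the lower bounds for selections and ends with a question that we leave open.

\subsection{Prerequisites}
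We use elementary probability and, in Section \ref{Emb}, Fourier series on $\{0,1\}^p$. Section \ref{SelII} uses Kirchheim's theorem \cite{Ki}: if $f$ is a locally Lipschitz map from an open subset of $\R^N$ to a metric space, then at almost every point $q$ there is a seminorm $u\mapsto\partial_uf(q)$ such that
\[
d(f(q+u),f(q))=\partial_uf(q)+o(|u|).
\]
It also uses two standard facts about Lipschitz curves in metric spaces: length is the integral of speed, and length is lower semicontinuous under uniform convergence.

\subsection{Notation and conventions}
We write $\eta(x)$ for $\eta(\{x\})$, and $\one[\,\cdot\,]$ for the indicator of a condition. The notation $X\subset L_1$ means that $X$ is isometric to a subset of an $L_1$-space. This covers $\ell_1^p$, Hamming cubes and Hilbert spaces. The relation $A\asymp B$ means that $A/B$ lies between two positive absolute constants.

\section{Random Cluster Decompositions}\label{Clus}
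Throughout this section, $X\subset L_1$ is finite. We define a random hierarchy of clusters that does not depend on any measure (Section \ref{Cuts}). We then bound the radii of these clusters with respect to an arbitrary measure (Section \ref{Radii}). The result needed later is Lemma \ref{SepLmm}.

\subsection{Cuts and clusters}\label{Cuts}
For real numbers we have $|a-b|=\int_\R|\one[a>\tau]-\one[b>\tau]|\,d\tau$. Integrating this identity gives numbers $\lambda_S\ge0$, indexed by the nonempty proper subsets $S\subset X$ (the \emph{cuts}), such that
\begin{equation}\label{cuts}
d(x,y)=\sum_{S\text{ separates }x,y}\lambda_S .
\end{equation}
Here $S$ \emph{separates} $x,y$ if it contains exactly one of them. We discard the cuts with $\lambda_S=0$. For $z\in X$, we let $S(z)$ be whichever of $S$ and $X\setminus S$ contains $z$.

\begin{dfn}[Clock of a cut, Cluster at time $t$]
Give each cut $S$ an independent exponential random variable $T_S$ of rate $\lambda_S$, its \emph{clock}. The \emph{cluster} of $z$ at time $t\ge0$ is
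\[
C_t(z):=\bigcap_{S:\,T_S\le t}S(z),\]
where the empty intersection is $X$. The clusters at time $t$ form a partition $\Pi_t$ of $X$.
\end{dfn}

By \eqref{cuts}, $\Prob\big(u\in C_t(z)\big)=e^{-t\,d(z,u)}$.

\begin{dfn}[Hierarchy, Random hierarchy, Separation level]
A \emph{hierarchy} is a sequence $(P_k)_{k\in\mathbb Z}$ of partitions of $X$, each refining the previous one, such that $P_k=\{X\}$ for all small $k$ and $P_k$ consists of singletons for all large $k$. The \emph{random hierarchy} is
\[
P_k:=\Pi_{t_k},\qquad t_k:=e^{k+\theta},
\]
where $\theta$ is uniform on $[0,1]$ and independent of the clocks. It is almost surely a hierarchy. The \emph{separation level} of distinct points $x,y$ is the largest $j$ for which they belong to the same member of $P_j$.
\end{dfn}

\subsection{Cluster radius: Properties and estimates}\label{Radii}

\begin{dfn}[Mean radius, Depth of an atom]
Let $\eta$ be a finite measure on $X$ with $\eta(z)>0$. The \emph{mean radius} about $z$ of a set $C\ni z$ is
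\[
R_\eta(z,C):=\frac1{\eta(C)}\sum_{u\in C}\eta(u)\,d(z,u).
\]
Given a hierarchy, $R_k(z)$ denotes $R_\eta(z,C)$ for the member $C$ of $P_k$ that contains $z$. The \emph{depth} of $z$ is
\[
H_\eta(z):=\min\Big\{\ln\frac{\eta(X)}{\eta(z)},\ |\supp\eta|-1\Big\}.
\]
\end{dfn}

Restricting $\eta$ to a subset that contains $z$ does not increase $H_\eta(z)$.

\begin{lmm}[Total radius]\label{RadLmm}
Let $g_\eta(t):=\E\,R_\eta(z,C_t(z))$. Then $\int_0^\infty g_\eta(t)\,dt\le H_\eta(z)$.
\end{lmm}
\begin{proof}
Write $C_t=C_t(z)$. The clocks are memoryless, so $C_t$ is a finite Markov chain that passes from $C$ to $C\cap S(z)$ at rate $\lambda_S$. (A cut whose clock has already rung leaves $C$ unchanged, so it may be kept in this description.) Put $\varphi(t):=\E\ln\eta(C_t)$. Using $\ln a\le a-1$, we get
\[
\varphi'(t)=\E\sum_S\lambda_S\ln\frac{\eta(C_t\cap S(z))}{\eta(C_t)}
\le-\E\sum_S\lambda_S\frac{\eta(C_t\setminus S(z))}{\eta(C_t)}=-g_\eta(t).
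\]
The last equality holds because $\sum_S\lambda_S\one[u\notin S(z)]=d(z,u)$. Since $\varphi(0)=\ln\eta(X)$ and $\varphi\ge\ln\eta(z)$, the integral of $g_\eta$ is at most $\ln(\eta(X)/\eta(z))$.

For the other bound, note that $R_\eta(z,C_t)\le\sum_{u\in\supp\eta}d(z,u)\one[u\in C_t]$. Hence
\[
g_\eta(t)\le\sum_{u\in\supp\eta\setminus\{z\}}d(z,u)\,e^{-t\,d(z,u)},
\]
and each summand has integral $1$.
\end{proof}

\begin{lmm}[Radii from the separation level onward]\label{SepLmm}
Let $x\ne y$ have separation level $j$ in the random hierarchy, and let $\eta(z)>0$. Then
\[
\E\sum_{k\ge j}\big(R_k(z)+R_{k+1}(z)\big)\le4\,d(x,y)\,H_\eta(z).
\]
\end{lmm}
\begin{proof}
The sum equals $R_j(z)+2\sum_{k>j}R_k(z)$. In the first two steps we condition on $\theta$.

\step{1. The separation level} If $j=k$, then the first clock of a cut separating $x,y$ rings during $(t_k,t_{k+1}]$. Given everything up to time $t_k$, this has probability at most $(t_{k+1}-t_k)\,d(x,y)=(e-1)\,t_k\,d(x,y)$. Since $R_k(z)$ is known at time $t_k$,
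\begin{equation}\label{atlevel}
\E\,R_j(z)\le(e-1)\,d(x,y)\sum_kt_k\,g_\eta(t_k).
\end{equation}

\step{2. The later levels} Fix a cut $S$, and let $\eta_S$ be the restriction of $\eta$ to $S(z)$. The random variable $R_{\eta_S}(z,C_t(z))$ does not depend on $T_S$, because intersecting with $S(z)$ removes no $\eta_S$-mass. On the event $\{T_S\le t\}$ it equals $R_\eta(z,C_t(z))$. Therefore
\[
\E\big(\one[T_S\le t]\,R_\eta(z,C_t(z))\big)=\Prob(T_S\le t)\,g_{\eta_S}(t)\le\lambda_S\,t\,g_{\eta_S}(t).
\]
If $k>j$, then $T_S\le t_k$ for some $S$ separating $x,y$. Hence
\begin{equation}\label{later}
\E\sum_{k>j}R_k(z)\le\sum_{S\text{ separates }x,y}\lambda_S\sum_kt_k\,g_{\eta_S}(t_k).
\end{equation}

\step{3. Averaging over the scales} For any measurable $g\ge0$,
\[
\int_0^1\sum_ke^{k+\theta}g(e^{k+\theta})\,d\theta=\int_0^\infty g(t)\,dt.
\]
Apply this to \eqref{atlevel} and \eqref{later}, and use Lemma \ref{RadLmm}, \eqref{cuts} and $H_{\eta_S}(z)\le H_\eta(z)$. The total is at most $(e-1+2)\,d(x,y)H_\eta(z)$, and $e+1<4$.
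\end{proof}

\section{Lipschitz Selections I: Construction and Upper Bounds}\label{SelI}
We select a point by choosing a cluster and repeating the choice inside it (Section \ref{Runs}). In Section \ref{Moves} we compute the effect of adding or moving a piece of mass. The selection theorem follows in Section \ref{Main}. Until then, $X\subset L_1$ is finite.

\subsection{Selection along a hierarchy}\label{Runs}
Let $\xi_{k,C}$, for $k\in\mathbb Z$ and $C\subset X$, be independent exponential variables of rate $1$, independent of the hierarchy. The same variables will serve for all measures.

\begin{dfn}[Successor, Run, Selected point]
Fix a hierarchy. Let $\alpha$ be a finite measure on $X$, and let $C\in P_k$ have $\alpha(C)>0$. The \emph{children} of $C$ are the members of $P_{k+1}$ contained in $C$. The \emph{$\alpha$-successor} of $C$ is the child $C'$ with $\alpha(C')>0$ that minimizes $\xi_{k+1,C'}/\alpha(C')$. Ties, which have probability zero, are broken by a fixed ordering of the subsets of $X$.

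Repeatedly passing to the successor gives the \emph{$\alpha$-run} from $C$. It ends at a singleton, whose element is denoted by $\sigma_{k,C}(\alpha)$. For $\mu\in\cP(X)$ we set $\sigma(\mu):=\sigma_{k,X}(\mu)$, where $k$ is any level with $P_k=\{X\}$.
\end{dfn}

The variable $\xi_{k+1,C'}/\alpha(C')$ is exponential of rate $\alpha(C')$. So the successor of $C$ is $C'$ with probability $\alpha(C')/\alpha(C)$. Different levels use independent variables, and hence $\sigma_{k,C}(\alpha)$ has law $\alpha|_C/\alpha(C)$. In particular, $\sigma$ is a random selection on $\cP(X)$.

\subsection{The cost of adding and moving mass}\label{Moves}

\begin{lmm}[Adding mass]\label{InsLmm}
Fix a hierarchy. Let $\eta=\alpha+h\delta_z$ with $h>0$, let $C_k$ be the member of $P_k$ that contains $z$, and suppose $\alpha(C_j)>0$. Then
\[
\alpha(C_j)\;\E\,d\big(\sigma_{j,C_j}(\alpha),\sigma_{j,C_j}(\eta)\big)\le h\sum_{k\ge j}\big(R_k(z)+R_{k+1}(z)\big),
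\]
where the mean radii are taken with respect to $\eta$.
\end{lmm}
\begin{proof}
\step{1. How the runs can part} On a set that does not contain $z$, the measures $\alpha$ and $\eta$ agree. So if both runs enter the same such set, they end at the same point.

Now let $k\ge j$ and $\alpha(C_k)>0$. Passing from $\alpha$ to $\eta$ increases the mass of the child $C_{k+1}$ and changes no other child of $C_k$. Hence the $\eta$-successor of $C_k$ is either its $\alpha$-successor or $C_{k+1}$. It follows that, for a child $C\ne C_{k+1}$, the event
\[
A_{k,C}:=\{\text{the $\alpha$-successor of $C_k$ is $C$, and the $\eta$-successor is $C_{k+1}$}\}
\]
has probability
\[
\frac{\alpha(C)}{\alpha(C_k)}-\frac{\alpha(C)}{\eta(C_k)}=\frac{h\,\alpha(C)}{\alpha(C_k)\,\eta(C_k)}.
\]
It also follows that the $\eta$-run reaches $C_k$ whenever the $\alpha$-run does. The latter happens with probability $\alpha(C_k)/\alpha(C_j)$, independently of $A_{k,C}$. Thus the runs can end at different points only if, for some pair $(k,C)$, the $\alpha$-run reaches $C_k$ and $A_{k,C}$ occurs. For a given pair, this has probability
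\begin{equation}\label{part}
\frac{h\,\alpha(C)}{\alpha(C_j)\,\eta(C_k)}.
\end{equation}

\step{2. The cost of parting} The event in \eqref{part} involves only variables of levels at most $k+1$. Conditioned on it, the $\alpha$-run ends at a point $u$ of law $\alpha|_C/\alpha(C)$, and the $\eta$-run ends at a point $u'$ of law $\eta|_{C_{k+1}}/\eta(C_{k+1})$. Since $d(u,u')\le d(z,u)+d(z,u')$, the conditional mean of $d(u,u')$ is at most
\[
\frac1{\alpha(C)}\sum_{w\in C}\alpha(w)\,d(z,w)+R_{k+1}(z).
\]
Multiply by \eqref{part} and sum over the children $C\ne C_{k+1}$ of positive mass. The result is
\[
\frac h{\alpha(C_j)}\left(\frac1{\eta(C_k)}\sum_{w\in C_k\setminus C_{k+1}}\alpha(w)\,d(z,w)+\frac{\alpha(C_k\setminus C_{k+1})}{\eta(C_k)}R_{k+1}(z)\right).
\]
The expression in parentheses is at most $R_k(z)+R_{k+1}(z)$. Summing over $k$ gives the lemma.
\end{proof}

From now on, $\sigma$ is defined with the random hierarchy.

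\begin{prp}[Moving mass]\label{MovePrp}
Let $\mu=\rho+h\delta_x$ and $\nu=\rho+h\delta_y$ be probability measures, where $\rho\ge0$, $h>0$ and $x\ne y$. Put $\eta:=\rho+h\delta_x+h\delta_y$. Then
\[
\E\,d(\sigma(\mu),\sigma(\nu))\le4h\,d(x,y)\big(H_\eta(x)+H_\eta(y)\big).
\]
\end{prp}
\begin{proof}
Condition on the hierarchy. Let $j$ be the separation level of $x,y$, and let $V\in P_j$ contain both points. For $k\le j$, the measures $\mu$ and $\nu$ agree on every member of $P_k$, so their runs coincide up to level $j$. If the runs do not pass through $V$ at that level, they end at the same point. They pass through $V$ with probability $\mu(V)=\nu(V)>0$, independently of the later levels. Therefore
\begin{align*}
\E\,d(\sigma(\mu),\sigma(\nu))&=\mu(V)\,\E\,d\big(\sigma_{j,V}(\mu),\sigma_{j,V}(\nu)\big)\\
&\le\mu(V)\,\E\,d\big(\sigma_{j,V}(\mu),\sigma_{j,V}(\eta)\big)+\nu(V)\,\E\,d\big(\sigma_{j,V}(\nu),\sigma_{j,V}(\eta)\big).
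\end{align*}
Since $\eta=\mu+h\delta_y=\nu+h\delta_x$, Lemma \ref{InsLmm} bounds the right side by
\[
h\sum_{z\in\{x,y\}}\ \sum_{k\ge j}\big(R_k(z)+R_{k+1}(z)\big).
\]
Now average over the hierarchy and apply Lemma \ref{SepLmm}.
\end{proof}

\subsection{The selection theorem}\label{Main}

\begin{thm}[Random Lipschitz selection]\label{SelThm}
Let $X\subset L_1$, finite or not. There is a random selection $\sigma$ on $\cP(X)$ such that $d_\sigma(\mu,\nu):=\E\,d(\sigma(\mu),\sigma(\nu))$ has the following properties.
\begin{enumerate}
\item[(a)] If $\mu,\nu\in X[n]$, then $d_\sigma(\mu,\nu)\le8\ln(n+1)\,W(\mu,\nu)$.
\item[(b)] If $\mu,\nu$ have at most $s$ atoms each, then $d_\sigma(\mu,\nu)\le16s\,W(\mu,\nu)$.
\item[(c)] For all $\mu,\nu\in\cP(X)$ and every coupling $\pi$ of them,
\[
d_\sigma(\mu,\nu)\le4\sum_{\pi(x,y)>0}\pi(x,y)\,d(x,y)\Big(2+\ln\frac1{\mu(x)}+\ln\frac1{\nu(y)}\Big).
\]
\end{enumerate}
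\end{thm}
\begin{proof}
First let $X$ be finite, and let $\sigma$ be as above. The function $d_\sigma$ satisfies the triangle inequality, so Proposition \ref{MovePrp} can be summed along any sequence of moves from $\mu$ to $\nu$.

(a) Take an optimal matching and move the $n$ points one at a time. In each move $h=1/n$ and $\eta(X)=(n+1)/n$, so both depths are at most $\ln(n+1)$.

(b) Take an optimal coupling $\pi$ and move the masses $\pi(x,y)$ one at a time. Every measure that occurs is carried by $\supp\mu\cup\supp\nu$, so all depths are less than $2s$.

(c) Divide each mass $\pi(x,y)>0$ into $N$ equal parcels. In round $i=1,\dots,N$, move the $i$th parcel of every pair with $x\ne y$. During round $i$, the current mass at $x$ is at least $(1-i/N)\mu(x)$, and the current mass at $y$ is at least $((i-1)/N)\nu(y)$. So in the move from $x$ to $y$ we have
\[
H_\eta(x)\le\ln\frac{1+1/N}{(1-i/N)\mu(x)}\quad(i<N),\qquad
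H_\eta(y)\le\ln\frac{1+1/N}{((i-1)/N)\nu(y)}\quad(i>1).
\]
In the two excluded cases, the depth is at most $\ln(2N/\pi(x,y))$. As $N\to\infty$, the averages of these bounds over $i$ tend to $1+\ln(1/\mu(x))$ and $1+\ln(1/\nu(y))$, because $\int_0^1\ln(1/\tau)\,d\tau=1$.

Finally, let $X$ be arbitrary. Let $\Omega:=\prod_{\mu\in\cP(X)}\supp\mu$, a compact Hausdorff space, and let $\sigma(\mu)$ be its coordinate maps. For a finite set $\mathcal F\subset\cP(X)$, consider the Radon probability measures on $\Omega$ under which $\sigma(\mu)$ has law $\mu$ for each $\mu\in\mathcal F$ and (a)--(c) hold for all pairs in $\mathcal F$. They form a weak$^*$ compact set. It is nonempty by the finite case, applied to the union of the supports, with the remaining coordinates held constant. These compact sets have the finite intersection property, and any measure in their intersection gives the required selection.
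\end{proof}

\begin{rmk}[Multisets of different sizes]
By (c), $\Lip(\sigma)\le8(1+\ln n)$ on the set of all measures whose atoms have mass at least $1/n$. This set contains $X[1]\cup\dots\cup X[n]$.
\end{rmk}

\section{Embeddings of Multiset Spaces into $L_1$}\label{Emb}
A random selection is itself a map into a space of integrable functions. We use this in Section \ref{Inh} to answer the first research question, and in Section \ref{Cube} to treat Hamming cubes.

\subsection{Inherited embeddability and optimality of the distortion}\label{Inh}
The lower bound below is due to Khot and Naor \cite{KN}. We repeat their argument in order to record its form for multisets of a prescribed size.

\begin{prp}[Lower bound from codes]\label{KNprp}
If $p\ge2$ is even and $2^{p/2}\le n$, then $c_1(\{0,1\}^p[n])\ge p/100$.
\end{prp}
\begin{proof}
We may assume $p\ge34$, since distortion is at least $1$. Identify the cube with $\mathbb F_2^p$. At most $2^{0.47p}$ vectors have weight at most $p/10$. A random subspace of dimension $p/2$ contains a given nonzero vector with probability at most $2^{-p/2}$. Hence there is a subspace $V$ of dimension $p/2$ such that every nonzero vector of $V^\perp$ has weight greater than $p/10$.

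Let $\kappa:=|V|/n$ and $\mu_x:=\frac1n\sum_{v\in V}\delta_{x+v}+(1-\kappa)\delta_0$. Translation gives $W(\mu_x,\mu_{x+e_i})\le\kappa$. Integrating the $1$-Lipschitz function $\dist(\cdot,y+V)$ gives $W(\mu_x,\mu_y)\ge\kappa\dist(x+y,V)$. For independent uniform $x,y$, this last distance is at most $p/10$ with probability at most $2^{-0.03p}\le1/2$. So $\E\,W(\mu_x,\mu_y)\ge\kappa p/20$.

If $b:\mathbb F_2^p\to\{0,1\}$ is $V$-invariant, then $\widehat b$ is supported on $V^\perp$. Therefore
\[
\E|b(x)-b(y)|=2\sum_{u\ne0}\widehat b(u)^2\le\frac{20}p\sum_u|u|\,\widehat b(u)^2=\frac5p\sum_{i=1}^p\E|b(x)-b(x+e_i)|.
\]
By decomposition into level sets, as in \eqref{cuts}, the inequality between the two ends holds for $V$-invariant maps into $L_1$. Apply it to $x\mapsto\Phi(\mu_x)$, where $\Phi$ is noncontracting and $D$-Lipschitz. We get $\kappa p/20\le5D\kappa$.
\end{proof}

\begin{thm}[Optimal distortion]\label{EmbThm}
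For every metric space $X$ and every $n\ge1$,
\[
c_1(X)\le c_1(X[n])\le8\ln(n+1)\,c_1(X).
\]
The order $\log n$ cannot be improved, because $c_1(\ell_1[n])\ge\lfloor\log_2n\rfloor/50$.
\end{thm}
\begin{proof}
The first inequality holds because $x\mapsto\delta_x$ is an isometric embedding of $X$ into $X[n]$.

For the second, let $f:X\to L_1(\Sigma)$ be noncontracting and $D$-Lipschitz. Give $X$ the metric $d'(x,y):=\|f(x)-f(y)\|_1$. Its transportation distance $W'$ satisfies $W\le W'\le DW$. Let $\sigma$ be the selection that Theorem \ref{SelThm} provides for $(X,d')$, defined on a probability space $\Omega$. Put
\[
\Phi(\mu):=f\circ\sigma(\mu)\in L_1(\Omega\times\Sigma).
\]
Then $\|\Phi(\mu)-\Phi(\nu)\|_1=\E\,d'(\sigma(\mu),\sigma(\nu))$. By \eqref{coupling} and Theorem \ref{SelThm}(a), this lies between $W(\mu,\nu)$ and $8\ln(n+1)D\,W(\mu,\nu)$.

The last statement is Proposition \ref{KNprp} with $p=2\lfloor\log_2n\rfloor$.
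\end{proof}

\subsection{Hamming cubes and hashing}\label{Cube}

\begin{crl}[Distortion for cubes]\label{CubeCrl}
For $p\ge1$ and $n\ge2$, we have $c_1(\{0,1\}^p[n])\asymp\min\{p,\log n\}$.
\end{crl}
\begin{proof}
The bound $O(\log n)$ is Theorem \ref{EmbThm}. The bound $p$ holds because $\frac12\|\mu-\nu\|_1\le W(\mu,\nu)\le\frac p2\|\mu-\nu\|_1$. For the lower bound, apply Proposition \ref{KNprp} to a subcube whose dimension is the largest even integer not exceeding $\min\{p,2\log_2n\}$. (The case $p=1$ is trivial.)
\end{proof}

\begin{crl}[Data-independent hashing]\label{HashCrl}
Let $X=\{0,1\}^p$ and $L=8\ln(n+1)$.
\begin{enumerate}
\item[(a)] For each $r>0$ there is a random function $\psi$ on $X[n]$ such that, for all $\mu,\nu$,
\[
e^{-LW(\mu,\nu)/r}\le\Prob\big(\psi(\mu)=\psi(\nu)\big)\le e^{-W(\mu,\nu)/r}.
\]
\item[(b)] $X[n]$ embeds with distortion at most $3L$ into the Hamming cube of dimension $24n^2p^2$.
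\end{enumerate}
\end{crl}
\begin{proof}
Let $b(\mu)$ be the $i$th coordinate of $\sigma(\mu)$, where $i$ is uniform in $\{1,\dots,p\}$ and independent of $\sigma$. Then $q:=\Prob(b(\mu)\ne b(\nu))$ lies between $W(\mu,\nu)/p$ and $LW(\mu,\nu)/p$.

(a) Concatenate a Poisson number, with mean $p/r$, of independent copies of $b$. The collision probability is $e^{-pq/r}$.

(b) Concatenate $N=24n^2p^2$ independent copies. If $\mu\ne\nu$, then $q\ge1/(np)$. By Chernoff's inequality, the number of differing bits lies outside $[Nq/2,3Nq/2]$ with probability at most $2e^{-Nq/12}\le2e^{-2np}$. There are at most $4^{np}/2$ pairs, and $4<e^2$, so some outcome works for all of them.
\end{proof}

Part (a) achieves the approximation factor of \cite{JWZ} without the powers of $\log\log n$ and without any dependence on the data set.

\section{Lipschitz Selections II: Growth of the Constants}\label{SelII}
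On the real line, quantile functions give a selection with $\Lip(\sigma)=1$. We show that in the plane, parts (a) and (b) of Theorem \ref{SelThm} are already of optimal order. The proof repeatedly replaces an atom by a small two-point cluster. Each replacement keeps the cost incurred at the larger scales and adds a fixed amount of its own.

\subsection{Frames and their strength}
Let $\sigma$ be a random selection on a set $\mathcal M\subset\cP(\R^2)$, defined on a probability space $\Omega$, with $\Lip(\sigma)\le L<\infty$. The plane has its Euclidean metric. For a locally Lipschitz map $f$ of a planar variable, we write $|\nabla f|:=\partial_{e_1}f+\partial_{e_2}f$. For a map of two planar variables $(a,b)$, the symbols $|\nabla_af|$ and $|\nabla_bf|$ denote the same quantity in each variable separately.

\begin{dfn}[Frame, Free mass, Strength]
A \emph{frame} consists of a nonempty finite family of pairwise disjoint closed discs $\overline B(y_k,r_k)$, a nonempty open set $U$ disjoint from these discs, and a measure $\rho$ carried by the centers $y_k$. We require that $m:=1-\rho(\R^2)>0$ and that $\rho+m\delta_x\in\mathcal M$ for all $x\in U$. The number $m$ is the \emph{free mass}.

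For $\mu\in\mathcal M$ carried by $U$ and the centers, put
\[
F(\mu):=\big(r_k\one[\sigma(\mu)=y_k]\big)_k\in L_1(\Omega;\ell_1),
\]
and let $f(x):=F(\rho+m\delta_x)$ for $x\in U$. The \emph{strength} of the frame is $\operatorname{ess\,sup}_U|\nabla f|/m$.
\end{dfn}

Distinct centers satisfy $|y_k-y_l|\ge r_k+r_l$, and points $x\in U$ satisfy $|x-y_k|\ge r_k$. Hence
\begin{equation}\label{Flip}
\|F(\mu)-F(\nu)\|\le\E|\sigma(\mu)-\sigma(\nu)|\le L\,W(\mu,\nu).
\end{equation}
In particular, $f$ is $Lm$-Lipschitz, and \emph{the strength of any frame is at most $2L$}.

\begin{lmm}[Splitting the free mass]\label{SplitLmm}
Suppose a frame has free mass $m$ and strength at least $A$. Suppose also that $\mu_{a,b}:=\rho+\frac m2(\delta_a+\delta_b)$ belongs to $\mathcal M$ for all $a,b\in U$. Then there is a frame of strength at least $A+\frac14$ whose measure is $\rho+\frac m2\delta_a$ for some $a\in U$.
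\end{lmm}
\begin{proof}
Fix $\varepsilon:=1/100$ and $r_*:=\min_kr_k$. By Lebesgue's differentiation theorem, there is an open axis-parallel square $Q$, with closure in $U$, on which $|\nabla f|$ has mean at least $(A-\varepsilon)m$. Let $r>0$ be so small that $Lr/r_*<\varepsilon$ and the closed $2r$-neighborhood of $Q$ lies in $U$. Consider the open set
\[
G:=\{(x-v,x+v):x\in Q,\ r/2<|v|<r\}\subset\R^4.
\]
It is invariant under the exchange of its two planar coordinates. We write $\Avg$ for the mean over $G$. For $(a,b)\in G$, define
\[
g(a,b):=F(\mu_{a,b}),\qquad\chi(a,b):=\one[\sigma(\mu_{a,b})=a]\in L_1(\Omega).
\]
By \eqref{Flip}, $g$ is Lipschitz and $|\nabla_bg|\le Lm$.

The map $\chi$ is locally Lipschitz. Indeed, let $(a',b')\in G$ with $|a-a'|,|b-b'|\le r/2$. If exactly one of the events $\sigma(\mu_{a,b})=a$ and $\sigma(\mu_{a',b'})=a'$ occurs, then the two selected points are at least $r/2$ apart. So $\|\chi(a,b)-\chi(a',b')\|\le(2L/r)\,W(\mu_{a,b},\mu_{a',b'})$.

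\step{1. Translating the cluster} Put $g_v(x):=F(\mu_{x-v,x+v})$ for $x\in Q$. By \eqref{Flip}, $\|g_v-f\|\le Lm|v|$ on $Q$. The integral of $\partial_{e_i}g_v$ over $Q$ is the integral of the lengths of the images of the segments of $Q$ parallel to $e_i$. So lower semicontinuity of length and Fatou's lemma give
\[
\liminf_{v\to0}\int_Q|\nabla g_v|\ge\int_Q|\nabla f|.
\]
After decreasing $r$, the mean of $|\nabla g_v|$ on $Q$ is therefore at least $(A-2\varepsilon)m$ whenever $|v|<r$. The seminorm property gives $|\nabla g_v|\le|\nabla_ag|+|\nabla_bg|$ almost everywhere on $G$. Since $g(a,b)=g(b,a)$, the two terms have equal means. Hence
\begin{equation}\label{old}
\Avg|\nabla_bg|\ge(A-2\varepsilon)\frac m2.
\end{equation}

\step{2. Turning the cluster} The functions $\chi(x-v,x+v)$ and $\chi(x+v,x-v)$ are indicators of disjoint events of probability $m/2$ each. Their distance in $L_1(\Omega)$ is thus $m$. Fix $x$, and let $v$ travel once around a circle $|v|=\varrho\in(r/2,r)$ at unit speed. Then $\chi(x-v,x+v)$ describes a closed curve of length at least $2m$.

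For almost every $(x,\varrho)$, the speed of this curve is almost everywhere at most $|\nabla_a\chi|+|\nabla_b\chi|$. The circle has length at most $2\pi r$, so
\begin{equation}\label{turn}
\Avg\big(|\nabla_a\chi|+|\nabla_b\chi|\big)\ge\frac m{\pi r}.
\end{equation}

\step{3. Comparing the two atoms} Let $\widetilde\chi(a,b):=\chi(b,a)$, so that $\Avg|\nabla_a\chi|=\Avg|\nabla_b\widetilde\chi|$. We have
\[
\widetilde\chi=1-\chi-\sum_k\one[\sigma(\mu_{a,b})=y_k].
\]
Consequently, $|\nabla_b\widetilde\chi|\le|\nabla_b\chi|+|\nabla_bg|/r_*\le|\nabla_b\chi|+Lm/r_*$. Together with \eqref{turn}, this gives
\begin{equation}\label{new}
r\Avg|\nabla_b\chi|\ge\Big(\frac1\pi-\varepsilon\Big)\frac m2.
\end{equation}

\step{4. The new frame} Add \eqref{old} and \eqref{new}. Since $1/\pi-3\varepsilon>1/4$, the inequality
\[
|\nabla_bg|+r|\nabla_b\chi|>\Big(A+\frac14\Big)\frac m2
\]
holds on a subset of $G$ of positive measure. By Fubini's theorem, there is a point $a$ for which it holds on a subset of positive measure of $U':=\{b:(a,b)\in G\}$.

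The disc $\overline B(a,r)$ lies in $U$ and is disjoint from $U'\subset U$. Add this disc to the frame, add $\frac m2\delta_a$ to $\rho$, and replace $U$ by $U'$. The new frame has free mass $m/2$, and its map is $f'(b)=(g(a,b),r\chi(a,b))$. Since norms add in $\ell_1$, we have $|\nabla f'|=|\nabla_bg|+r|\nabla_b\chi|$ wherever both terms are defined. So the new frame has strength at least $A+\frac14$.
\end{proof}

\subsection{Lower bounds and a further question}

\begin{thm}[Growth of the Lipschitz constant]\label{LowThm}
Let $X$ be a real normed space with $\dim X\ge2$.
\begin{enumerate}
\item[(a)] Every random selection on $X[n]$ satisfies $\Lip(\sigma)\ge\lfloor\log_2n\rfloor/12$.
\item[(b)] Every random selection on the measures with at most $s$ atoms satisfies $\Lip(\sigma)\ge(s-1)/12$.
\end{enumerate}
If also $X\subset L_1$, then the optimal constants have order $\log n$ (for $n\ge2$) and $s$, respectively.
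\end{thm}
\begin{proof}
Restrict $\sigma$ to the measures carried by a two-dimensional subspace. By John's theorem, this subspace has a Euclidean norm within a factor $\sqrt2$ of the given one. Since $8\sqrt2<12$, it suffices to prove the bounds in the Euclidean plane with $8$ in place of $12$. Let $L:=\Lip(\sigma)$, which we may assume finite.

(a) Put $J:=\lfloor\log_2n\rfloor$. Begin with a frame that has one disc, with center $y_0$, and the measure $\rho=(1-2^J/n)\delta_{y_0}$, which may be zero. Its free mass is $2^J/n$, and its strength is at least $0$. Lemma \ref{SplitLmm} applies $J$ times in succession, because all masses remain multiples of $1/n$. The final frame has strength at least $J/4$. Hence $2L\ge J/4$.

(b) Repeat the argument with $n=2^{s-1}$. Then the initial measure $\rho$ is zero, and every measure used has at most $s$ atoms.

The matching upper bounds are parts (a) and (b) of Theorem \ref{SelThm}.
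\end{proof}

Part (b) shows that the dependence on the masses in Theorem \ref{SelThm}(c) is necessary for selections. Its proof does not apply to embeddings into $L_1$ that do not come from a selection. We have not been able to decide the following.

\begin{question}
Let $X\subset L_1$. Do the probability measures on $X$ with at most $s$ atoms, of arbitrary weights, embed into $L_1$ with distortion $O(\log s)$? Theorem \ref{SelThm} gives this bound when the weights are at least $s^{-O(1)}$, and the bound $16s$ in general.
\end{question}

\end{document}
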